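# The probability that a Ginibre matrix is stable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the lower-tail large deviations of the rightmost eigenvalue of real and complex elliptic Ginibre matrices, and we solve the associated planar Coulomb problem with a straight hard wall. In particular, an $n\times n$ matrix with i.i.d. centred real Gaussian entries is Hurwitz stable with probability $(1.3628\ldots)^{-n^2/4+o(n^2)}$. For complex matrices we expand the logarithm of the probability down to the constant term. The expansion contains the term $(\log n)^3/96\pi^2$. The proofs rest on an exact finite-$n$ form of the dimensional reduction of Bothner and Little. Its real version shows that the real eigenvalues of a real Ginibre matrix are distributed as annihilating Brownian motions started from the GOE.

## 1. Introduction

Fix $\gamma>0$. Let $M$ be a real ($\beta=1$) or complex ($\beta=2$) $n\times n$ matrix, with Hermitian part $H$ and anti-Hermitian part $K$, and with density proportional to
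$$\exp\Big(-\frac{\operatorname{tr}H^2}{2a}-\frac{\operatorname{tr}KK^*}{2b}\Big),\qquad a=\frac{1+\gamma}{2\beta\gamma n},\quad b=\frac a\gamma .$$
This is the elliptic Ginibre ensemble with $\tau=(\gamma-1)/(\gamma+1)$. Its eigenvalues $z_j$ fill the ellipse with semi-axes $1$ and $1/\gamma$. For $\gamma=1$ the entries are i.i.d. with variance $1/n$. We study
$$P_n^\beta(s)=\mathbb P\big(\max_j\operatorname{Re}z_j\le s\big),$$
the probability that May's system $\dot x=(M-s)x$ is stable [May].

### Previous results

The upper tail, $s>1$, has speed $n$. It was determined by Xu and Zeng [XZ] and by Byun, Lee and Oh [BLO].

The lower tail, $s<1$, has speed $n^2$. Large deviation principles [BZ, PH, BFK, WZ] lead to the problem
$$\text{minimise }\int Q\,d\nu-\iint\log|z-w|\,d\nu\,d\nu,\qquad Q(x+iy)=\frac{2\gamma}{1+\gamma}(x^2+\gamma y^2),\tag{1}$$
over probability measures on $\{\operatorname{Re}z\le s\}$. For $\gamma=1$, Armstrong, Serfaty and Zeitouni [ASZ] described the minimiser qualitatively. They identified it for $s\le-\sqrt2$, where all its mass lies on the wall. This fully confined phase was recently extended to higher dimensions and to Riesz gases [BFMS, BLY]. To our knowledge, neither the minimiser nor the rate was known for any $s\in(-\sqrt2,1)$, including $s=0$. In that range (1) is a free boundary problem.

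Explicit rates are known for Hermitian matrices [DM], for the spectral radius [CMV], and for holes that can be treated by balayage [C2]. Expansions of Ginibre hole probabilities down to the constant term are known for rotation-invariant holes (Charlier [C1], extending Forrester [F]). Their unbounded terms have orders $n^2$, $n\log n$, $n$, $\sqrt n$ and $\log n$.

### New results

Put $\kappa=\gamma/\pi$. For $\theta\in(0,\pi)$ let
$$A=1+\kappa\theta,\quad r=(A-\kappa\sin\theta\cos\theta)^{-1/2},\quad s=r(A\cos\theta-\kappa\sin\theta),\quad m=s-r\cos\theta .\tag{2}$$
Then $ds/d\theta=-r^3\sin\theta\,(A^2-\kappa^2\sin^2\theta)<0$, so $\theta\mapsto s$ is a bijection onto $(-\sqrt{1+\gamma},1)$. **Throughout, $s$ is fixed in this interval.** On $J=[m-r,m+r]$ write $x=m+r\cos\varphi$ with $\varphi\in[0,\pi]$, and set
$$\rho(x)=\frac2\pi\Big(Ar\sin\varphi+\kappa(x-s)\log\Big|\frac{\sin\frac{\varphi+\theta}2}{\sin\frac{\varphi-\theta}2}\Big|\Big),\qquad \rho=0\text{ off }J.\tag{3}$$

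**Theorem 1 (rate function).** For $\beta=1,2$ we have $n^{-2}\log P_n^\beta(s)\to-\frac\beta2I(s)$, where
$$I(s)=-\log r+s\Big(2m+\frac\kappa3r^3\sin^3\theta\Big).$$
As $s\uparrow1$, $I(s)\sim\frac{64\sqrt2\,\gamma}{105\pi}(1-s)^{7/2}$.

Thus the transition at the spectral edge has order $7/2$, whereas it has order $3$ in [DM, CMV]. For $\gamma=1$ and $s=0$, let $x_0=4.4934\ldots$ be the least positive root of $\tan x=x$. Then $\theta=x_0-\pi$, and
$$\mathbb P(M\text{ is stable})=\Big(\frac{x_0^3}{\pi(1+x_0^2)}\Big)^{-\beta n^2/4+o(n^2)} .$$

**Theorem 2 (equilibrium measure).** Let
$$\Omega=\{x+iy:\ x\in J,\ |y|\le\pi\rho(x)/(2\gamma)\},\qquad \Pi(x+iy)=\min(x,s)+iy .$$
The minimiser of (1) is the image under $\Pi$ of the measure $\frac\gamma\pi\mathbf 1_\Omega\,dx\,dy$.

In words, the part of $\Omega$ beyond the wall is pushed horizontally onto the wall. The wall carries mass $p=\int_s^\infty\rho$.

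Let $\Phi$ be the standard normal distribution function, and put
$$\psi(v)=-\log\Phi\Big(\frac{-v}{\sqrt{2\pi}}\Big),\qquad \eta(v)=\psi(v)-\mathbf 1_{v>0}\Big(\frac{v^2}{4\pi}+\log v\Big),$$
$$c_0=\int_{\mathbb R}\eta(v)\,dv,\qquad c_1=\int_{\mathbb R}\Big(\frac{v\eta(v)}{2\pi}-\frac{\mathbf 1_{v>1}}v\Big)dv .$$

**Theorem 3 (full expansion).** Let $L=\sqrt{8\pi\gamma n}$ and $\lambda=\log(2rL\sin^2\theta)$. There is an absolute constant $C_*$ such that, for $\beta=2$,
$$\begin{aligned}\log P_n^\beta(s)={}&-I(s)n^2-n\int_s^\infty\rho(x)\log\big(L(x-s)\big)dx-c_0\rho(s)\frac nL+\frac{\mathcal P(\lambda)}{4\pi^2}\\&-\frac1{24}\log\big(r^4(A^2-\kappa^2\sin^2\theta)\big)+C_*+O\Big(\frac{\log^2n}{\sqrt n}\Big),\end{aligned}$$
where
$$\mathcal P(\lambda)=\frac{\lambda^3}3-\lambda^2+(\theta^2-2c_1)\lambda+\frac{2A}\kappa\big((\lambda+1+c_1)\cot\theta+\theta\big)-\theta^2-2\int_0^\theta\alpha^2\cot\alpha\,d\alpha .$$

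The coefficient of $n\log n$ is $-p/2$. The coefficient of $(\log n)^3$ is $1/96\pi^2$, for all $s$ and $\gamma$. No such term occurs in the rotation-invariant expansions of [C1].

### The dimensional reduction

Bothner and Little [BL1] studied the complex ensemble at the spectral edge, in the limit of weak non-Hermiticity. By integrating out the imaginary parts, they turned a planar gap probability into a multiplicative statistic of the Airy process with an error-function weight. The bulk analogue is in [BL2]. We show that their reduction is exact for all $n$ and $\gamma$, and that it has a real counterpart. Put
$$a_0=\frac{a^2}{a+b}=\frac1{2\beta n},\qquad T=\frac{ab}{a+b}=\frac1{2\beta\gamma n},\qquad\text{so that } a_0+T=a .$$
Let $u_1<\dots<u_n$ have the GOE or GUE density, proportional to $|\Delta(u)|^\beta\prod_je^{-u_j^2/2a_0}$, where $\Delta$ is the Vandermonde determinant. Let $B_j$ be independent standard Brownian motions started from the $u_j$.

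**Theorem 4 (real parts).**

(a) For $\beta=2$, the configuration $\{\operatorname{Re}z_j\}$ has the law of $\{B_j(T)\}$.

(b) For $\beta=1$, let all particles start *single* and follow the $B_j$. When two single particles $i,j$ meet, they form a *pair*, which thereafter sits at $(B_i+B_j)/2$ and no longer interacts. The singles and the pairs at time $T$ have the same joint law as the real eigenvalues of $M$ and the real parts of its conjugate pairs.

The singles are annihilating Brownian motions. Tribe and Zaboronski [TZ] found that the $n\to\infty$ bulk limit of the real eigenvalues has the same kernel as such a system; the edge limit is treated in [GPTZ]. Part (b) is an exact finite-$n$ form of this coincidence.

## 2. Proof of Theorem 4

**Complex case.** The eigenvalue density is proportional to $|\Delta(z)|^2\prod_j e^{-x_j^2/2a-y_j^2/2b}$. Let $X,Y,U,N$ be independent centred Gaussians with variances $a,b,a_0,T$, and let $Z=X+iY$. The sum $U+N$ has the law of $X$. Given $U+N=x$, the variable $aU/a_0$ is Gaussian with mean $x$ and variance $b$. Hence, for bounded measurable $f$,
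$$\mathbb E\big[e^{\xi Z+\xi'\bar Z}f(X)\big]=e^{-b(\xi^2+\xi'^2)}\,\mathbb E\big[e^{(\xi+\xi')aU/a_0}f(U+N)\big].$$
Comparing Taylor coefficients gives
$$\mathbb E[Z^i\bar Z^jf(X)]=\mathbb E[p_i(U)p_j(U)f(U+N)],$$
where $p_i$ is a polynomial of degree exactly $i$. (For $a=b$ this is the diagonalisation of horizontal Toeplitz operators [EV].)

Take determinants over $0\le i,j<n$ and apply Andréief's identity on both sides. This gives $\mathbb E\prod f(\operatorname{Re}z_j)=C\,\mathbb E\prod f(B_j(T))$. The choice $f=1$ shows that $C=1$, and these functionals determine the law.

**Real case.** For bounded measurable $f,k$, let $\Xi$ be the product of $f$ over the real eigenvalues and of $k$ over the real parts of the conjugate pairs. Define $\Xi'$ in the same way from the singles and pairs at time $T$. It suffices to show that $\mathbb E\,\Xi=C\,\mathbb E\,\Xi'$ with $C$ independent of $f,k$.

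Let $\mathsf g_t$ be the centred Gaussian density of variance $t$. For $0\le i,j<n$ put
$$e_i(t,x)=\partial_x^i\mathsf g_t(x),\qquad D_{ij}(t;x,x')=e_i(t,x)e_j(t,x')-e_j(t,x)e_i(t,x').$$
The Lehmann–Sommers density gives the Pfaffian formula $\mathbb E\,\Xi=C\operatorname{Pf}\mathsf A$ [LS, S, FN], where, with $z=x+\mathrm iy$,
$$\mathsf A_{ij}=\iint_{x<x'}D_{ij}(a;x,x')f(x)f(x')\,dx\,dx'+2\mathrm i\iint_{y>0}D_{ij}(a;z,\bar z)\,k(x)\operatorname{erfc}\Big(\frac y{\sqrt T}\Big)dx\,dy .\tag{4}$$
For odd $n$ the matrix is bordered by the column $\int e_i(a,x)f(x)dx$. We derive the same formula for $\Xi'$.

*Step 1: a Pfaffian for fixed starting points.* This extends [TZ, Theorem 3]. For $x\le x'$, let $w_t(x,x')$ be the expectation of $\Xi'$ for two particles started from $x,x'$ at time $t$. We claim that
$$\mathbb E[\Xi'\mid u]=\operatorname{Pf}\,[w_0(u_i,u_j)]_{i<j},\tag{5}$$
bordered for odd $n$ by $\mathbb E[f(B_i(T))\mid u]$.

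Consider $\operatorname{Pf}[w_t(B_i(t),B_j(t))]$, bordered in the same way and stopped at the first collision. It is a bounded martingale, because each monomial is a stopped product of independent martingales. If no collision occurs, its final value is $\prod f(B_j(T))$. Otherwise, almost surely exactly two neighbours $i,i+1$ meet first, at some point $x$. At that time rows $i$ and $i+1$ agree outside their $2\times2$ block. The Pfaffian therefore factors as $w_t(x,x)$ times the Pfaffian of the other $n-2$ particles. The first factor is the expected contribution of the new pair. The strong Markov property and induction on $n$ give (5).

*Step 2: averaging over the GOE.* The density of $u$ is proportional to $\det[e_i(a_0,u_j)]$. By (5) and de Bruijn's formula, $\mathbb E\,\Xi'=C\operatorname{Pf}\mathsf A'$ with
$$\mathsf A'_{ij}=\iint_{u<u'}D_{ij}(a_0;u,u')\,w_0(u,u')\,du\,du' .$$
For odd $n$ the border agrees with that of $\mathsf A$, because $e_i$ solves the heat equation.

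Split $w_0$ according to whether the two particles meet. The function $D_{ij}$ is an antisymmetric solution of the heat equation. By the reflection principle, the paths that do not meet contribute the first term of (4).

For the paths that meet, write $(u,u')=(c-v,c+v)$, so that $du\,du'=2\,dc\,dv$. Their contribution to $w_0$ is $(k*\mathsf g_{T/2})(c)\operatorname{erfc}(v/\sqrt T)$. Moreover $D_{ij}(t;c-v,c+v)$ is a linear combination, with constant coefficients, of products $\mathsf g_{t/2}^{(l)}(c)\,\mathsf g_{t/2}^{(q)}(v)$ with $q$ odd. The convolution in $c$ changes $a_0$ to $a$. So we obtain the second term of (4) once we show that, for odd $q$,
$$\int_0^\infty \mathsf g^{(q)}_{a_0/2}(v)\operatorname{erfc}\Big(\frac v{\sqrt T}\Big)dv=\mathrm i\int_0^\infty \mathsf g^{(q)}_{a/2}(-\mathrm iy)\operatorname{erfc}\Big(\frac y{\sqrt T}\Big)dy .\tag{6}$$
We have $\mathsf g^{(q)}_{t/2}(v)=\pm\frac1\pi\int_0^\infty\omega^qe^{-t\omega^2/4}\sin(\omega v)\,d\omega$. Integration by parts gives
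$$\int_0^\infty\sin(\omega v)\operatorname{erfc}\Big(\frac v{\sqrt T}\Big)dv=\frac{1-e^{-T\omega^2/4}}\omega,\qquad\int_0^\infty\sinh(\omega y)\operatorname{erfc}\Big(\frac y{\sqrt T}\Big)dy=\frac{e^{T\omega^2/4}-1}\omega .$$
Since $a=a_0+T>T$, Fubini's theorem applies and gives (6). Hence $\mathsf A'=\mathsf A$. ∎

## 3. Proof of Theorem 1

For a potential $W$ on $\mathbb R$, let $E(W)$ be the minimum over probability measures of
$$\mathcal E_W(\mu)=\int W\,d\mu-\iint\log|x-x'|\,d\mu\,d\mu .$$
Put
$$V_0(x)=2x^2,\qquad V(x)=2x^2+2\gamma(x-s)_+^2 .$$

### Reduction to one dimension

Let $\Lambda_n(T')=\mathbb E\prod_j\Phi\big((s-u_j)/\sqrt{T'}\big)$. For $\beta=2$, Theorem 4 gives $P_n^\beta(s)=\Lambda_n(T)$. For $\beta=1$ and any $T'>T$ we claim that
$$\Lambda_n(T)\le P_n^1(s)\le2^n\Big(\frac{T'}{T'-T}\Big)^{n/4}\Lambda_n(T').\tag{7}$$
The lower bound holds because no particle lies to the right of $\max_jB_j(T)$.

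For the upper bound let $h(t,x)=\Phi((s-x)/\sqrt{T'-t})$. Then $h_t+\frac12h_{xx}=0$. Since $0\le-(\log\Phi)''\le1$,
$$\big(\partial_t+\tfrac14\partial_x^2\big)h^2=-\tfrac12h^2(\log h)_{xx}\le\frac{h^2}{2(T'-t)} .$$
Let $X_j(t)$ be the positions of the $n$ particles, each pair counted twice. There are at most $n/2$ pairs, and each has generator $\frac14\partial_x^2$. By Itô's formula, $(T'-t)^{n/4}\prod_jh(t,X_j(t))$ is a supermartingale. As $h(T,x)\ge\frac12$ for $x\le s$, this proves (7).

For continuous $W$ of quadratic growth, [AGZ, §2.6.1] gives
$$n^{-2}\log\int|\Delta(u)|^\beta e^{-\frac{\beta n}2\sum W(u_j)}du\to-\tfrac\beta2E(W).$$
Also $c_\epsilon e^{-(1+\epsilon)x_+^2/2}\le\Phi(-x)\le e^{-x_+^2/2}$ for every $\epsilon>0$. Finally, $E(V)$ is concave in $\gamma$, hence continuous. Take $T'=(1+\epsilon)T$, and let $n\to\infty$ and then $\epsilon\to0$. We obtain the limit in Theorem 1, with $I(s)=E(V)-E(V_0)$.

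### The one-dimensional problem

We use the following standard facts [ST, Ch. IV]. If $W\in C^{1,1}$ is uniformly convex, its equilibrium measure is supported on an interval $[m-r,m+r]$, where $(m,r)$ minimises
$$\frac1\pi\int_0^\pi W(m+r\cos\varphi)\,d\varphi-2\log r .\tag{8}$$
If $W'(m+r\cos\varphi)=\sum_{k\ge1}w_k\cos k\varphi$, the density is $\frac1{2\pi}\sum w_k\sin k\varphi$. Equivalently, the density is $\frac1{2\pi^2}\int G(x,x')W''(x')dx'$, where
$$G(x,x')=\log\Big|\frac{\sin\frac{\varphi+\varphi'}2}{\sin\frac{\varphi-\varphi'}2}\Big|=2\sum_{k\ge1}\frac{\sin k\varphi\sin k\varphi'}k .\tag{9}$$

For $W=V$ and $s=m+r\cos\theta$, the critical point equations of the convex function (8) are
$$m=-\kappa r(\sin\theta-\theta\cos\theta),\qquad r^2(A-\kappa\sin\theta\cos\theta)=1 .$$
These are (2). Since $\partial_{\varphi'}G=\sin\varphi/(\cos\varphi'-\cos\varphi)$, integration by parts gives
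$$\int_s^{m+r}G(x,x')\,dx'=\theta r\sin\varphi+(x-s)G(x,s).\tag{10}$$
Hence the equilibrium measure $\mu$ of $V$ has the density (3). By (9), its mean is
$$\bar x=m+\tfrac\kappa3r^3\sin^3\theta .$$

Write $\langle\cdot\rangle$ for the average over $\varphi\in[0,\pi]$. Averaging the Euler–Lagrange equation once against $\mu$ and once in $\varphi$ gives
$$E(V)=\tfrac12\int V\,d\mu+\tfrac12\langle V\rangle-\log(r/2).$$
We have the identity $2V=(x-s)V'+4sx$. The differentiated Euler–Lagrange equation gives $\int V'd\mu=0$ and $\int xV'd\mu=1$, while (8) gives $\langle V'\rangle=0$ and $\langle xV'\rangle=2$. Therefore
$$E(V)=\tfrac34+s(m+\bar x)-\log(r/2).$$
Subtracting $E(V_0)=\frac34+\log2$ gives the formula for $I$.

Finally, $I'(s)=\int\partial_sV\,d\mu=4\bar x$. As $\theta\to0$ we have $\bar x\sim-\frac2{15}\kappa\theta^5$ and $1-s\sim\theta^2/2$. Integrating gives $I\sim\frac8{105}\kappa\theta^7$, which is the stated asymptotic formula. ∎

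## 4. Proof of Theorem 2

Let $\nu$ be the proposed measure and $S=\Pi(\Omega)$ its support. Let $\Omega_-$ be the part of the interior of $\Omega$ with $x<s$. On $\mathbb C\setminus J$ define
$$\omega(\xi)=\int\frac{\rho(x)\,dx}{\xi-x},\qquad F(\xi)=\Big(1+\frac1\gamma\Big)\xi-\frac{\omega(\xi)}{2\gamma}.$$
The boundary values on $J$ are $\omega_\pm=V'/2\mp i\pi\rho$. Hence
$$F_\pm(x)=\min(x,s)\pm\frac{i\pi\rho(x)}{2\gamma}.$$
So the boundary values of $F$ trace the curve $\Pi(\partial\Omega)$. This curve has winding number $1$ on $\Omega_-$ and $0$ off $S$.

The function $F$ has a simple pole at infinity. By the argument principle it takes each value off $S$ exactly once, and it takes no value in $\Omega_-$. Being open, $F$ is therefore injective, and so it omits its own boundary values. Thus $F$ maps $\mathbb C\setminus J$ conformally onto $\mathbb C\setminus S$. Let $\xi(z)$ be its inverse. By the definition of $F$, $\operatorname{Im}\xi(z)$ has the sign of $\operatorname{Im}z$.

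Next we compute $C(z)=\int d\nu(w)/(z-w)$. On $\Omega$ put $\tilde\omega(x+iy)=V'(x)/2-2i\gamma y$. Then $(\tilde\omega,\Pi)=(\omega_\pm,F_\pm)$ on $\partial\Omega$. On both sides of the line $x=s$,
$$d\tilde\omega\wedge d\Pi=2i(1+\gamma)\,dx\wedge dy .$$
Consider $\frac1{2\pi i}\oint\omega\,dF/(z-F)$, taken anticlockwise around $J$. The contour may be collapsed onto $J$, because $F'$ has only integrable singularities.

By residues, this integral equals $\omega(\xi(z))$ for $z\notin S$, and it equals $0$ for $z\in\Omega_-$. By Stokes' theorem on $\Omega$, it equals $\frac{1+\gamma}\gamma C(z)-\mathbf 1_{\Omega_-}(z)\,\tilde\omega(z)$. Hence
$$C=\frac\gamma{1+\gamma}\,\omega\circ\xi\quad\text{off }S,\qquad C=\frac{2\gamma}{1+\gamma}(x-i\gamma y)=\partial_zQ\quad\text{in }\Omega_- .$$

The function $U=Q-2\int\log|\cdot-w|\,d\nu(w)$ is continuous, and $\partial_zU=\partial_zQ-C$. So $U$ is constant on $\Omega_-$. Off $S$, substituting $z=F(\xi)$ gives
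$$U_y=4\gamma\operatorname{Im}\xi,\qquad U_x=\operatorname{Re}\big(4\xi-2\omega(\xi)\big).$$
Since $\operatorname{Im}\xi(z)\to0$ as $z\to S$, the function $U$ is also constant along the part of $S$ on the wall. It is therefore constant on all of $S$.

Off $S$, the function $U$ increases with $|y|$. The map $F$ preserves $(-\infty,m-r)$. On this half-line $4\xi-2\omega(\xi)$ is increasing and vanishes at $m-r$, so $U_x<0$ there. Every point of $\{\operatorname{Re}z\le s\}$ lies vertically above or below either $S$ or this half-line. Hence $U\ge U|_S$ on the half-plane. These are the Frostman conditions, which characterise the minimiser [ST, Theorem I.3.3]. ∎

## 5. Proof of Theorem 3

From now on $\beta=2$. Let $Z_n(W)=\int\Delta(x)^2\prod_j e^{-nW(x_j)}dx$. By Theorem 4,
$$P_n^\beta(s)=\frac{Z_n(V_n)}{Z_n(V_0)},\qquad V_n(x)=2x^2+\frac1n\psi\big(L(x-s)\big).$$
On $\mathbb R$ we have $0\le\psi''\le1/2\pi$. The asymptotic expansion of the error function gives
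$$\psi(v)=\frac{v^2}{4\pi}+\log v+\frac{2\pi}{v^2}+O(v^{-4}),\qquad\psi(-v)=O(e^{-c|v|^2}),\tag{11}$$
as $v\to\infty$ in $|\arg v|\le\pi/8$. These expansions may be differentiated.

In this section $y=x-s$. Put
$$f=n(V_n-V)=\mathbf 1_{y>0}\log(Ly)+\eta(Ly).$$
By (11), $\|V_n'-V'\|_\infty=O(1/L)$. Let $\mu_n$ be the equilibrium measure of $V_n$, and let $J_n=[m_n-r_n,m_n+r_n]$ be its support. Since (8) is uniformly convex,
$$|m_n-m|+|r_n-r|=O(1/L).\tag{12}$$

The following proposition is proved in Section 6.

**Proposition 5.**
$$\log\frac{Z_n(V_n)}{Z_n(V_0)}=-n^2\big(E(V_n)-E(V_0)\big)-\frac1{24}\log\big(r^4(A^2-\kappa^2\sin^2\theta)\big)+O(1/L).$$

It remains to expand $n^2E(V_n)$. For an interval $K$, let $G_K$ be its kernel (9), and put
$$\mathcal B_K(f)=\iint_{K^2}G_K(x,x')f'(x)f'(x')\,dx\,dx' .$$

**Lemma 6.** The quantity $X=n^2\big(E(V)-E(V_n)\big)+n\int f\,d\mu$ satisfies
$$\mathcal B_{J\cap J_n}(f)\le4\pi^2X\le\mathcal B_{J\cup J_n}(f).$$

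*Proof.* For signed measures of total mass zero, let $(\nu,\nu')=-\iint\log|x-x'|\,d\nu\,d\nu'$ and $\|\nu\|^2=(\nu,\nu)$. On $K$ write $f=\sum f_k\cos k\varphi$ and $\nu_k=\int\cos k\varphi\,d\nu$. Then $\|\nu\|^2=2\sum\nu_k^2/k$. Taking the supremum over such measures on $K$ of finite energy,
$$\sup_\nu\Big(-\int f\,d\nu-\|\nu\|^2\Big)=\frac18\sum kf_k^2=\frac{\mathcal B_K(f)}{4\pi^2}.\tag{13}$$

Let $\nu=n(\mu_n-\mu)$. The Frostman conditions for $V$ and for $V_n$ give
$$\mathcal E_V(\mu_n)\ge E(V)+n^{-2}\|\nu\|^2,\qquad\mathcal E_{V_n}(\mu)\ge E(V_n)+n^{-2}\|\nu\|^2 .$$
The first inequality says that $X\le-\int f\,d\nu-\|\nu\|^2$. With (13), this is the upper bound.

The second says that $X\ge\|\nu\|^2$. On $J\cap J_n$ the function $f-2\int\log|\cdot-x'|\,d\nu(x')$ is constant. So every $\nu'$ of mass zero on $J\cap J_n$ satisfies
$$-\int f\,d\nu'-\|\nu'\|^2=2(\nu,\nu')-\|\nu'\|^2\le\|\nu\|^2 .$$
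With (13), this is the lower bound. ∎

**A coordinate.** For $x\in J$ with $x>s$, put $t=G(x,s)$. Equivalently, $\tanh\frac t2=\tan\frac\varphi2/\tan\frac\theta2$. Direct substitution gives
$$y=\frac{r\sin^2\theta}{\cosh t+\cos\theta},\qquad-\frac{dy}y=\sigma(t)\,dt,\qquad\sigma(t):=\frac{\sinh t}{\cosh t+\cos\theta}=\frac{\sin\varphi}{\sin\theta},$$
$$G(x,x')=\hat G(t,t'):=\min(t,t')+\log(1-e^{-t-t'})-\log(1-e^{-|t-t'|}).$$
Note that $\hat G$ does not depend on $\theta$. The point $y=1/L$ corresponds to $t=t_*$, where $t_*=\lambda+O(1/L)$.

We shall use the classical integral
$$\int_0^\infty\frac{dt}{\cosh t+\cos\theta}=\frac\theta{\sin\theta}=\int_0^\infty\frac{t\sinh t\,dt}{(\cosh t+\cos\theta)^2},\tag{14}$$
and two consequences of it, valid up to $O(\ell e^{-\ell})$ as $\ell\to\infty$:
$$\int_0^\ell t\sigma\,dt=\frac{\ell^2+\theta^2}2-\frac{\pi^2}6,\qquad\int_0^\ell\sigma^2dt=\ell-\theta\cot\theta-1 .\tag{15}$$
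The first is immediate at $\theta=0$, where $\sigma=1-2/(e^t+1)$, and its $\theta$-derivative is given by (14). The second follows from $\sigma^2+\sigma'=1-\cos\theta/(\cosh t+\cos\theta)$.

**Lemma 7.** There are absolute constants $c_2,c_3$ such that
$$\mathcal B_J(f)=\frac{\lambda^3}3+\theta^2\lambda-2\int_0^\theta\alpha^2\cot\alpha\,d\alpha+c_2+c_3+O(\lambda^2/L).$$
The same holds uniformly for intervals close to $J$, with their own values of $r,\theta,\lambda$.

*Proof.* The proof uses only that $s$ is an interior point of the interval, which gives the uniformity.

We first remove the dependence on the shape of $\psi$. Write $f=\hat f+\zeta(Ly)$ with $\hat f=\log\max(Ly,1)$. By (11), $\zeta$ is a fixed Lipschitz function with $\zeta'(v)=O((1+|v|)^{-3})$ and $\int\zeta'=0$. Therefore
$$Z(v'):=-\int\log|v-v'|\,\zeta'(v)\,dv=O\big((1+|v'|)^{-1}\big).$$
Now $G(x,x')=-\log|x-x'|+\log\big(2r\sin^2\frac{\varphi+\varphi'}2\big)$. The last term is integrable in $x$ and Lipschitz in $x$ near $s$, both uniformly in $x'\in J$. Hence
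$$\int_JG(x,x')\,L\zeta'(Ly)\,dx=Z(Ly')+O(1/L)$$
uniformly in $x'$. Integrate this against $(f+\hat f)'$, whose $L^1$ norm on $J$ is $O(\lambda)$. We get
$$\mathcal B_J(f)=\mathcal B_J(\hat f)+c_2+O(\lambda/L),\qquad c_2=\int_{\mathbb R}\Big(\zeta'(v)+\frac{2\cdot\mathbf 1_{v>1}}v\Big)Z(v)\,dv .$$

Next, $\mathcal B_J(\hat f)=\mathsf b(t_*,\theta)$, where
$$\mathsf b(\ell,\theta)=\iint_{[0,\ell]^2}\hat G(t,t')\,\sigma(t)\sigma(t')\,dt\,dt' .$$
At $\theta=0$, formula (15) and $-\int_0^\infty\log(1-e^{-t})dt=\pi^2/6$ give $\partial_\ell\mathsf b=\ell^2+O(\ell^2e^{-\ell})$. Thus
$$\mathsf b(\ell,0)=\ell^3/3+c_3+O(\ell^2e^{-\ell})$$
for an absolute constant $c_3$.

Finally we differentiate in $\theta$. Since $\partial_\theta\sigma\,dt=-dy/(r\sin\theta)$, formula (10) reads
$$\int_0^\infty\hat G(t,t')\,\partial_\theta\sigma(t')\,dt'=\theta\sigma(t)+\frac{t\sin\theta}{\cosh t+\cos\theta}.$$
For $t\le\ell$, truncating this integral at $t'=\ell$ costs $O(\ell e^{-\ell})$. By (14) and (15),
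$$\partial_\theta\mathsf b=2\theta\ell-2\theta^2\cot\theta+O(\ell^2e^{-\ell}),$$
uniformly for $\theta$ bounded away from $\pi$. Integrate from $0$ to $\theta$ and put $\ell=t_*$. ∎

**Lemma 8.** There is an absolute constant $c_4$ such that
$$n\int\eta(Ly)\rho\,dx=c_0\rho(s)\frac nL+\frac{\lambda^2+2c_1\lambda+\theta^2-c_4-\frac{2A}\kappa\big((\lambda+1+c_1)\cot\theta+\theta\big)}{4\pi^2}+O(\lambda/L).$$

*Proof.* Write $\eta(v)=2\pi\big(\mathbf 1_{v>1}v^{-2}+\tilde\eta(v)\big)$. Then $\int v\tilde\eta=c_1$, and $\int v^2|\tilde\eta|<\infty$ by (11). Put $\tilde\rho(y)=\rho(s+y)-\rho(s)$. Since $2\pi n/L^2=1/(4\pi\kappa)$, the left side of the lemma equals
$$c_0\rho(s)\frac nL+\frac1{4\pi\kappa}\Big(L\int_{\mathbb R}\tilde\eta(v)\tilde\rho(v/L)\,dv+\int_{1/L}^\infty\frac{\tilde\rho(y)}{y^2}\,dy\Big).\tag{16}$$

By (3), for all real $y$,
$$\tilde\rho(y)=\frac2\pi y\Big(-A\cot\theta+\kappa\log\frac{2r\sin^2\theta}{|y|}\Big)+O(y^2).$$
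So the first integral term in (16) is
$$\frac2\pi\Big((\kappa\lambda-A\cot\theta)c_1-\kappa\int v\log|v|\,\tilde\eta(v)\,dv\Big)+O(1/L).$$

For the second, the coordinate $t$ gives
$$\int_{1/L}^\infty\frac{\rho(s+y)}{y^2}\,dy=\frac2\pi\int_0^{t_*}\Big(\frac{A\sinh t}{\sin\theta}+\kappa t\Big)\sigma\,dt .$$
Here
$$\sigma\sinh t=\cosh t-\cos\theta-\frac{\sin^2\theta}{\cosh t+\cos\theta},\qquad\sinh t_*=Lr\sin^2\theta-\cos\theta+O(1/L).$$
Apply (14) and (15), and subtract $L\rho(s)=\frac2\pi LAr\sin\theta$. The second integral in (16) is then
$$-\frac{2A}\pi\big((\lambda+1)\cot\theta+\theta\big)+\frac\kappa\pi\Big(\lambda^2+\theta^2-\frac{\pi^2}3\Big)+O(\lambda/L).$$
This proves the lemma, with $c_4=\pi^2/3+2\int v\log|v|\,\tilde\eta(v)\,dv$. ∎

We can now finish. By (12), replacing $J$ by $J\cap J_n$ or $J\cup J_n$ changes the expression in Lemma 7 by $O(\lambda^2/L)$. Lemma 6 therefore gives
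$$-n^2\big(E(V_n)-E(V_0)\big)=-n^2I(s)-n\int f\,d\mu+\frac{\mathcal B_J(f)}{4\pi^2}+O(\lambda^2/L).$$
Inserting Lemmas 7 and 8 and using Proposition 5 proves Theorem 3, with $C_*=(c_2+c_3+c_4)/4\pi^2$. ∎

## 6. Proof of Proposition 5

For a fixed analytic potential, the term with coefficient $1/24$ is the known genus-one free energy [ACKM]. Near $s$, however, $V_n$ is controlled only in a strip of width of order $n^{-1/2}$. We check that the steepest descent analysis of [DKMVZ] works with lenses this thin. The interpolation with fixed endpoints follows [BWW].

Let $W(z)=V_n(m_n+r_nz)$. This change of variables leaves $\log Z_n+n^2E$ unchanged. For $\alpha\in[0,1]$ put $W_\alpha=(1-\alpha)V_0+\alpha W$. Its equilibrium measure is $\mu_\alpha=\frac2\pi h(x)\sqrt{1-x^2}\,dx$ on $[-1,1]$, where
$$h(z)=h_\alpha(z)=\frac1{4\pi}\int_{-1}^1\frac{W_\alpha'(z)-W_\alpha'(x)}{z-x}\frac{dx}{\sqrt{1-x^2}} .\tag{17}$$
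Put
$$q=\sqrt{z^2-1},\qquad g(z)=\int\log(z-x)\,d\mu_\alpha(x),\qquad\Theta(z)=2\int_1^zhq .$$
Then $W_\alpha'=2g'+4hq$. All estimates below are uniform in $\alpha$ and in large $n$.

**Step 1: analytic bounds.** Let $\delta_n=\delta n^{-1/2}$ and
$$\mathcal D_k=\{|\operatorname{Re}z|\le1,\ |\operatorname{Im}z|\le k\delta_n\}\ \cup\ \bigcup_\pm\{|z\mp1|\le(k+1)\epsilon\}.$$
By (11), $\psi''$ and $\psi'''$ are holomorphic and bounded in a strip about $\mathbb R$. So for small $\delta$ we have $|W_\alpha''|\le C$ and $\operatorname{Re}W_\alpha''\ge c>0$ on $|\operatorname{Im}z|\le3\delta_n$. Also by (11), $W_\alpha$ is holomorphic and bounded in fixed discs about $\pm1$.

In the strip, the quotient in (17) is an average of $W_\alpha''$. In the discs we use Cauchy's estimates. For small fixed $\delta$ and $\epsilon$, it follows that $h$ is holomorphic on $\mathcal D_3$, and
$$|h|\le C,\qquad\operatorname{Re}h\ge c\qquad\text{on }\mathcal D_3\cup\mathbb R .\tag{18}$$

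**Step 2: steepest descent.** Let $Y$ solve the usual Riemann–Hilbert problem for the $n$-th orthogonal polynomial with weight $e^{-nW_\alpha}$. Normalise it with $g$ and open a lens as follows. The lips leave $1$ along the curves $\arg\Theta^{2/3}=\pm2\pi/3$, and they leave $-1$ in the analogous way. Once they reach $\partial\mathcal D_1$ they follow it.

We have $\operatorname{Re}\Theta_\pm=0$ on $(-1,1)$. For $|x|\le1-\epsilon$ and $0<y\le\delta_n$, (18) gives
$$\partial_y\operatorname{Re}\Theta(x+iy)=-2\operatorname{Im}(hq)\le-c .$$
Near $1$ the map $\Theta^{2/3}$ is conformal, with uniform bounds, and real on the real axis; the point $-1$ is symmetric. Hence $\operatorname{Re}\Theta\le-c|\operatorname{Im}z|$ on the lips outside the discs $|z\mp1|<\epsilon$. There the jump entry $e^{2n\Theta}$ is $O(e^{-c\sqrt n})$. For real $x$ with $|x|\ge1+\epsilon$, (18) shows that the jump entry is $O(e^{-cnx^2})$.

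Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. Use the outer parametrix $N=\big(\frac{z-1}{z+1}\big)^{\sigma_2/4}$, and use Airy parametrices in the two discs of radius $\epsilon$. The error matrix $R$ has jump $I+\Delta_1/n+O(n^{-2})$ on the two circles, oriented clockwise. Near $1$, the Airy expansion gives
$$\Delta_1=\frac{N(\sigma_3+6i\sigma_1)N^{-1}}{72\,\Theta}=\frac{(z-6)\sigma_3+i(6z-1)\sigma_1}{72\,\Theta q}.$$
All other jumps of $R$ are $I+O(e^{-c\sqrt n})$ in $L^1\cap L^\infty$.

The contour depends on $n$, but it consists of a bounded number of uniformly Lipschitz arcs. So its Cauchy operators are uniformly bounded on $L^2$ [D], and the small-norm argument applies. The curve $\Gamma=\partial\mathcal D_2$ stays at distance at least $\epsilon$ from the circles, and at distance of order at least $\delta_n$ from the lips. Where $\Gamma$ crosses $\mathbb R$, the jump is analytic and its contour can be deformed. Thus on $\Gamma$
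$$R=I+O(1/n),\qquad R'=R_1'/n+O(n^{-2}),$$
where $R_1$ is the sum of the principal parts of $\Delta_1$ at $\pm1$.

**Step 3: the resolvent.** Let $\varrho_n$ be the one-point function for the weight $e^{-nW_\alpha}$. We use the standard identities
$$\varrho_n=\frac{e^{-nW_\alpha}}{2\pi i}\big(Y_{11}Y_{21}'-Y_{21}Y_{11}'\big),\qquad\int\frac{\varrho_n(x)\,dx}{z-x}=(Y^{-1}Y')_{11}(z).$$
On and outside $\Gamma$ we have $Y=RNe^{ng\sigma_3}$, up to conjugation by a constant diagonal matrix. The first column of $RN$ is holomorphic outside $\Gamma$, and by the maximum principle it is bounded there together with its derivative. Hence $\varrho_n(x)=O(e^{-cnx^2})$ for real $x$ outside $\Gamma$. Since $N^{-1}N'$ is off-diagonal, on $\Gamma$
$$(Y^{-1}Y')_{11}=ng'+\frac wn+O(n^{-2}),\qquad w=(N^{-1}R_1'N)_{11}.\tag{19}$$

We compute the part $w_+$ of $w$ that comes from $z=1$. Let $u=z-1$ and $k=h'(1)/h(1)$. Then
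$$\frac1{72\,\Theta q}=\frac{d_2}{u^2}+\frac{d_1}u+O(1),\qquad d_2=\frac1{192h(1)},\quad d_1=-\frac{3k+2}5\,d_2 .$$
The principal part of $\Delta_1$ at $1$ is $\chi_3\sigma_3+i\chi_1\sigma_1$, where
$$\chi_3=-\frac{5d_2}{u^2}+\frac{d_2-5d_1}u,\qquad\chi_1=\frac{5d_2}{u^2}+\frac{6d_2+5d_1}u .$$
Since $N\sigma_3N^{-1}=(z\sigma_3-i\sigma_1)/q$, we get
$$w_+=\frac{z\chi_3'+\chi_1'}q=\frac1{64h(1)\,q}\Big(\frac1{u^2}-\frac{1+k}u\Big).$$

**Step 4: integration in $\alpha$.** Let a dot denote $\partial_\alpha$. We have $\dot W_\alpha'=2\dot g'+4\dot hq$, and $\dot g'=O(z^{-2})$ at infinity. Also
$$\Big(\frac qu\Big)'=-\frac1{uq},\qquad\Big(\frac q{u^2}\Big)'=-\frac3{u^2q}-\frac1{uq}.$$
Integrating by parts and taking residues gives
$$\frac1{2\pi i}\oint_\Gamma\frac{\dot W_\alpha\,dz}{uq}=0,\qquad\frac1{2\pi i}\oint_\Gamma\frac{\dot W_\alpha\,dz}{u^2q}=\frac83\dot h(1).$$
Therefore $\frac1{2\pi i}\oint_\Gamma\dot W_\alpha w_+\,dz=\dot h(1)/(24h(1))$. By the symmetry $z\mapsto-z$, the point $-1$ contributes $\dot h(-1)/(24h(-1))$.

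Now $\partial_\alpha\log Z_n(W_\alpha)=-n\int\dot W_\alpha\varrho_n\,dx$ and $\partial_\alpha E(W_\alpha)=\int\dot W_\alpha\,d\mu_\alpha$. By Cauchy's formula and (19),
$$\partial_\alpha\big(\log Z_n(W_\alpha)+n^2E(W_\alpha)\big)=-\frac1{24}\,\partial_\alpha\log\big(h_\alpha(1)h_\alpha(-1)\big)+O(1/n).$$
Integrate over $\alpha\in[0,1]$, and note that $h_0=1$.

It remains to evaluate $h_1(\pm1)$. By (11) and (12), $W'(z)-rV'(m+rz)=O(1/L)$ on $[-1,1]$ and in fixed discs about $\pm1$. So by (17), up to $O(1/L)$, the values $h_1(\pm1)$ can be read off from (3) as $\varphi\to0$ and $\varphi\to\pi$:
$$h_1(\pm1)=r^2(A\pm\kappa\sin\theta)+O(1/L).$$
This proves Proposition 5. ∎
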